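\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\KK}{\mathbb K}
\newcommand{\PP}{\mathcal P}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\arccosh}{arccosh}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}[Th]{Remark}

\begin{document}
\title[Polynomials as proportional subspaces of $\ell^\infty$-spaces]{Banach spaces of polynomials as proportional subspaces of $\ell^\infty$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every compact subset of $\RR^n$ or $\CC^n$ has optimal polynomial meshes. In the real case, $(Cd/\sqrt\varepsilon)^n$ points recover the supremum norm of all polynomials of degree $d$ up to a factor $1+\varepsilon$, and for $d\ge2$ this is sharp up to the absolute constant $C$. These results come from a theorem on filtered algebras that extends one of A.~Brudnyi.
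\end{abstract}

\maketitle

\section{Main Results}

The \emph{Banach--Mazur distance} $d_{BM}(E,E')$ of two normed spaces of the same finite dimension is the infimum of $\|T\|\,\|T^{-1}\|$ over all isomorphisms $T:E\to E'$. We say that $E$ \emph{$\lambda$-embeds} into $\ell^\infty_N$ if $d_{BM}(E,E')\le\lambda$ for some subspace $E'\subset\ell_N^\infty$.

Let $K$ be a compact Hausdorff space and let $C(K)$ be the space of continuous functions on $K$ with values in $\KK=\RR$ or $\CC$. Write $\|f\|_A:=\sup_A|f|$. A finite set $A\subset K$ is \emph{$\lambda$-norming} for $E\subset C(K)$ if $\|f\|_K\le\lambda\|f\|_A$ for all $f\in E$. In this case restriction to $A$ $\lambda$-embeds $E$ into $\ell^\infty_{\card A}$.

Throughout, $F=\bigcup_{d\ge0}F_d\subset C(K)$ is a \emph{filtered algebra}: the $F_d$ are increasing subspaces of finite dimensions $n_d$, with $1\in F_0$ and $F_i\cdot F_j\subset F_{i+j}$. Brudnyi \cite[Th.~1.1]{Br} proved that for each $p\in\N$ the space $F_d$ has an $n_{pd}^{1/p}$-norming set of $n_{pd}$ points. If $n_d=O(d^k)$, this gives bounded distortion with $O((d\ln d)^k)$ points. We replace the dimension $n_{pd}$ in the distortion by a ratio of dimensions,
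\[
\rho(D,m):=\max_{\emptyset\ne S\subset K}\frac{\dim F_D|_S}{\dim F_m|_S},\qquad D\ge m\ge0.
\]

\begin{Th}\label{main}
Let $d,p\in\N$, $m\in\Z_+$, and put $D:=pd+2m$, $\rho:=\rho(D,m)$. There is a set $A\subset K$ with $\card A\le n_D$ which is $\rho^{1/p}$-norming for $F_d$. If $\KK=\RR$, the same set satisfies
\[
\|f\|_K\le\cosh\Bigl(\frac{\arccosh\rho}{p}\Bigr)\|f\|_A,\qquad f\in F_d.
\]
\end{Th}

Since $\rho(D,0)\le n_D$, the case $m=0$ contains Brudnyi's theorem. The gain comes from taking $m$ proportional to $pd$. Call $F$ \emph{hereditarily doubling} with constant $L$ if
\begin{equation}\label{doub}
\rho(2d,d)\le L\quad\text{for all}\quad d\in\N.
\end{equation}
This holds with $L=2^n$ whenever the filtration has $n$ \emph{generators}, that is, $F_d$ is spanned by the products $g_1^{\alpha_1}\cdots g_n^{\alpha_n}$ with $\sum w_i\alpha_i\le d$, for fixed $g_i\in C(K)$ and $w_i\in\N$; see Lemma~\ref{hilb}.

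\begin{Cor}\label{cor}
Assume \eqref{doub}. Let $\varepsilon\in(0,1]$, and let $\theta=\frac12$ if $\KK=\RR$, $\theta=1$ if $\KK=\CC$. Put $p:=\lceil\varepsilon^{-\theta}\log_2(2L^2)\rceil$. Then for every $d\in\N$ the space $F_d$ has a $(1+\varepsilon)$-norming set of at most
\[
n_{3pd}\le L\,(3p)^{\log_2L}\,n_d
\]
points. If moreover $n_d\le\hat cd^k$ for all $d\in\N$, then $C(L,k)\,\hat c\,(d/\varepsilon^{\theta})^k$ points suffice.
\end{Cor}

Condition \eqref{doub} also controls the metric structure of $K$. For real $F$ the \emph{Dubiner pseudometric} (cf.\ \cite{Du}) is
\[
\mathfrak d(x,y):=\sup\Bigl\{\frac{|\arccos f(x)-\arccos f(y)|}{d}\,:\ d\in\N,\ f\in F_d,\ \|f\|_K\le1\Bigr\}.
\]

\begin{Th}\label{dub}
Let $\KK=\RR$, assume \eqref{doub}, and let $\delta\in(0,1]$. A subset of $K$ with all pairwise $\mathfrak d$-distances greater than $\delta$ has at most $C(L)\,n_{\lceil1/\delta\rceil}$ points. Hence $K$ is covered by this many closed $\mathfrak d$-balls of radius $\delta$.
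\end{Th}

One might hope to remove the logarithm under the growth assumption of \cite{Br} alone. This is impossible, even if the growth is two-sided.

\begin{Prop}\label{counter}
For all $k\in\N$ and $\lambda\ge1$ there are a real filtered algebra $F$ and constants $c,C>0$ such that for every $d\ge2$ we have $cd^k\le n_d\le Cd^k$, while $F_d$ does not $\lambda$-embed into $\ell^\infty_N$ unless $N\ge c(d\ln d)^k$.
\end{Prop}

\section{Basic Example: Polynomials on Compact Sets}

Let $\PP_d^n$ denote the polynomials on $\KK^n$ of degree at most $d$ with coefficients in $\KK$, and give $\PP_d^n|_K$ the supremum norm on the compact set $K\subset\KK^n$. A sequence of $\lambda$-norming sets for the spaces $\PP_d^n|_K$, with fixed $\lambda$ and of cardinality $O(d^n)$, is called an \emph{optimal mesh}.

Kro\'o \cite{Kr} constructed optimal meshes on convex polytopes and smooth star-like domains, and conjectured that they exist on all convex bodies. Dai and Prymak \cite{DP} proved this conjecture. Other known cases include $C^{1,1}$ domains \cite{Pi} and, very recently, uniformly perfect subsets of $\RR$ \cite{PV} and quasicircles in $\CC$ \cite{PPV}. For general $K$ the best previous bound, even for $n=1$, appears to be $O((d\ln d)^n)$, see \cite[Prop.~23]{BBCL}, \cite{Br} and the discussion in \cite{PPV}. Theorem~\ref{main} shows that no assumption on $K$ is needed, and that the cardinality can be arbitrarily close to the dimension.
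\medskip

\noindent (A) \emph{For every compact $K\subset\KK^n$, $d\in\N$ and $\delta>0$ there is $A\subset K$ with}
\[
\card A\le(1+\delta)^n\dim\PP_d^n|_K\quad\text{\emph{and}}\quad\|f\|_K\le\Bigl(2+\frac2\delta\Bigr)^n\|f\|_A,\quad f\in\PP_d^n.
\]

For example, every compact subset of $\CC$ has a $4$-norming set of at most $2d+2$ points in degree $d$. By Faber's theorem on Lebesgue constants, no bound independent of $d$ is possible for $\delta=0$, already on an interval.

In the real case we determine the worst-case size in the whole range of the parameters. Let $N(n,d,\lambda)$ be the least $N$ such that, for every compact $K\subset\RR^n$, the space $\PP_d^n|_K$ has a $\lambda$-norming set of at most $N$ points. Define $N'(n,d,\lambda)$ in the same way using arbitrary $\lambda$-embeddings into $\ell_N^\infty$.
\medskip

\noindent (B) \emph{For all $n\ge1$, $d\ge2$ and $\lambda=\cosh t$, $t>0$,}
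\[
\frac1{85}\Bigl(1+\frac dn+\frac dt\Bigr)\le N'(n,d,\lambda)^{1/n}\le N(n,d,\lambda)^{1/n}\le17\Bigl(1+\frac dn+\frac dt\Bigr).
\]
\emph{In particular, for $\lambda=1+\varepsilon\le2$ both $N$ and $N'$ lie between $(cd/\sqrt\varepsilon)^n$ and $(Cd/\sqrt\varepsilon)^n$ with absolute constants $c,C>0$.}
\medskip

If $K$ lies in a real algebraic variety of dimension $k$, Corollary~\ref{cor} gives $O((d/\sqrt\varepsilon)^k)$ points, with a constant depending only on the variety and on $n$. Next, Theorem~\ref{dub} specializes to the following statement.
\medskip

\noindent (C) \emph{For $\delta\in(0,1]$, every compact $K\subset\RR^n$ is covered by $C(n)\,\delta^{-n}$ balls of radius $\delta$ in its Dubiner metric.}
\medskip

Our last application concerns the family $\widetilde\PP_{d,n}$ of all real spaces $\PP_d^n|_K$ such that no nonzero polynomial vanishes on $K$. Its closure in the Banach--Mazur compactum contains every $\PP_d^n|_S$ of dimension $\binom{n+d}{n}$, as one sees by passing to small closed neighbourhoods of $S$. Let $H_{d,n}(\varepsilon)$ be the logarithm of the least number of open $d_{BM}$-balls of radius $1+\varepsilon$ that cover this closure. Brudnyi \cite[\S2]{Br} proved
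\[
H_{d,n}(\varepsilon)\le C(n)\,d^{2n}(1+\ln d)^{n+1}\varepsilon^{-n}\bigl(\ln\tfrac1\varepsilon\bigr)^{n+1}
\]
and asked for the sharp asymptotics.
\medskip

\noindent (D) \emph{There are $c,C,\varepsilon_0>0$, depending only on $n$, such that for all $d\ge2$ and $\varepsilon\in(0,\varepsilon_0]$}
\[
c\,d^n\varepsilon^{-n/2}\le H_{d,n}(\varepsilon)\le C\,d^n\bigl(\varepsilon^{-n/2}+\ln d\bigr).
\]

\begin{Rem}
Property (D) gives the exact order $(d/\sqrt\varepsilon)^n$ of the entropy as soon as $\varepsilon\le\min\{\varepsilon_0,(\ln d)^{-2/n}\}$. We do not know whether the term $\ln d$ is necessary. We do not claim that the dependence on $\delta$ in (A), or on $\varepsilon$ in the complex case of Corollary~\ref{cor}, is sharp. Our points are obtained from \emph{weighted} Fekete points, so (A) does not decide the conjecture of Bos \cite{Bo} that ordinary Fekete points of a proportionally higher degree are norming.
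\end{Rem}

\section{Proofs}

We begin with three lemmas on a finite set $X$. In them $U$ and $W$ are nonzero spaces of $\KK$-valued functions on $X$ such that
\begin{equation}\label{hyp}
1\in U\qquad\text{and}\qquad\dim W|_S\le\rho\dim U|_S\quad\text{for all }S\subset X.
\end{equation}
For a space $V$ of functions on $X$, a set $B\subset X$ is \emph{$V$-independent} if $\dim V|_B=\card B$.

\begin{Lm}\label{greedy}
If $B$ is $W$-independent and $t:B\to[1,\infty)$, then there is a $U$-independent set $J\subset B$ with $\prod_{x\in B}t(x)\le\prod_{x\in J}t(x)^\rho$.
\end{Lm}

\begin{proof}
Enumerate $B$ so that $t(b_1)\ge\dots\ge t(b_N)$, and let $B_i:=\{b_1,\dots,b_i\}$. Put $b_i$ in $J$ when $\dim U|_{B_i}>\dim U|_{B_{i-1}}$. Then $J$ is $U$-independent, and \eqref{hyp} gives $i\le\rho\card(J\cap B_i)$. Multiply this inequality by $\ln t(b_i)-\ln t(b_{i+1})\ge0$, where $t(b_{N+1}):=1$, and sum over $i$.
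\end{proof}

The next lemma is the main step. Interpolating at Fekete points after multiplication by a localizing kernel is a known device in regular settings, see \cite{LO,Bo}. Here the points and the kernel are found together, from a single extremal problem. The optimization over $T$ below is a one-sided form of the radial isotropic position of Barthe \cite{Ba} and Forster \cite{Fo}.

\begin{Lm}\label{key}
There is $A\subset X$ with $\card A=\dim W$ such that $\|g\|_X\le\rho\|g\|_A$ for every function $g$ satisfying $gh^2\in W$ for all $h\in U$.
\end{Lm}

\begin{proof}
Since $X$ has finitely many subsets, it suffices to obtain the constant $\rho'$ for each $\rho'>\rho$. Let $r:=\dim U$ and $N:=\dim W$. Let $u(x)\in\KK^r$ and $w(x)\in\KK^N$ be the vectors of values at $x$ of bases of $U$ and $W$. We scale the first basis so that $0<|u(x)|\le1$ on $X$, where $|\cdot|$ is the Euclidean norm. For $a=(a_1,\dots,a_N)\in X^N$ and an invertible $r\times r$ matrix $T$ of operator norm $\|T\|\le1$ put
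\[
\Phi(a,T):=\frac{|\det(w(a_1),\dots,w(a_N))|\cdot|\det T|^{2\rho'}}{\prod_{i=1}^N|Tu(a_i)|^2}.
\]

We first show that $\Phi$ attains its supremum, which is clearly positive. If $\Phi(a,T)\ne0$, the points $a_i$ are distinct and form a $W$-independent set. Lemma~\ref{greedy} with $t=|Tu|^{-2}$ gives a $U$-independent set $J$ with
\[
\prod_{i=1}^N|Tu(a_i)|^2\ge\prod_{x\in J}|Tu(x)|^{2\rho}.
\]
Complete the vectors $u(x)$, $x\in J$, to a basis of $\KK^r$ by coordinate vectors. Hadamard's inequality and $\|T\|\le1$ give $\prod_{x\in J}|Tu(x)|\ge c|\det T|$. Here $c>0$ does not depend on $a$ and $T$, because there are only finitely many such bases. Thus $\Phi(a,T)\le C|\det T|^{2(\rho'-\rho)}$. So the supremum may be taken over a compact set $\{\|T\|\le1,\ |\det T|\ge c'\}$, on which $\Phi$ is continuous.

Fix a maximizer $(a,T)$. Put $A:=\{a_1,\dots,a_N\}$, $q(x):=|Tu(x)|^2$ and $v(x):=Tu(x)/|Tu(x)|$. Let $\ell_1,\dots,\ell_N\in W$ be the Lagrange basis for $A$. Replacing $a_i$ by $x$ does not increase $\Phi$, so by Cramer's rule
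\begin{equation}\label{lag}
|\ell_i(x)|\le\frac{q(x)}{q(a_i)},\qquad x\in X.
\end{equation}
Next, let $P$ be the orthogonal projection onto the line spanned by a unit vector $\xi\in\KK^r$. For $0\le s<1$ the matrix $(I-sP)T$ is admissible, and
\[
0\ge\ln\frac{\Phi(a,(I-sP)T)}{\Phi(a,T)}=2\rho'\ln(1-s)-\sum_{i=1}^N\ln\bigl(1-(2s-s^2)|\langle v(a_i),\xi\rangle|^2\bigr).
\]
Dividing by $2s$ and letting $s\to0^+$ we get
\begin{equation}\label{bessel}
\sum_{i=1}^N|\langle v(a_i),\xi\rangle|^2\le\rho'.
\end{equation}

Now fix $x\in X$ and let $h(y):=\langle Tu(y),v(x)\rangle$, the inner product being linear in its first argument. Then $h\in U$, $h(x)^2=q(x)$ and $|h(a_i)|^2=q(a_i)|\langle v(a_i),v(x)\rangle|^2$. We interpolate $gh^2\in W$ on $A$ and apply \eqref{lag} and \eqref{bessel}:
\begin{align*}
|g(x)|\,q(x)&=\Bigl|\sum_{i=1}^N\ell_i(x)g(a_i)h(a_i)^2\Bigr|\\
&\le q(x)\,\|g\|_A\sum_{i=1}^N|\langle v(a_i),v(x)\rangle|^2\le\rho'q(x)\,\|g\|_A.\qedhere
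\end{align*}
\end{proof}

The third lemma is used only for Theorem~\ref{dub}, and we take $\KK=\RR$ in it. Given weights $\mu:X\to(0,\infty)$, let
\[
\kappa_V(x):=\max\{f(x)^2:\ f\in V,\ \|f\|_{L^2(\mu)}\le1\}
\]
be the reciprocal Christoffel function of a space $V$. Estimates of such functions for given measures were used to construct meshes in \cite{BV}. We choose the measure instead.

\begin{Lm}\label{ratio}
For each $\rho'>\rho$ there is $\mu$ such that $\kappa_W\le\rho'\kappa_U$ on $X$.
\end{Lm}

\begin{proof}
For $V=U,W$ let $G_V(\mu)$ be the Gram determinant in $L^2(\mu)$ of a fixed basis of $V$. Jacobi's formula gives $\partial\ln G_V/\partial\mu(x)=\kappa_V(x)$. By the Cauchy--Binet formula, $G_V(\mu)=\sum_Bc_B\prod_{x\in B}\mu(x)$, where $B$ runs over the maximal $V$-independent sets and all $c_B>0$.

Let $\mu\in[1,\infty)^X$. Then $G_U(\mu)\ge c\prod_{x\in J}\mu(x)$ for every $U$-independent $J$. In particular $G_U(\mu)\ge c\max\mu$, and $G_W\le CG_U^\rho$ by Lemma~\ref{greedy}. Therefore $\ln G_W-\rho'\ln G_U\to-\infty$ as $\max\mu\to\infty$, and this function attains its maximum on $[1,\infty)^X$. At a maximum point all its partial derivatives are nonpositive, which is the assertion.
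\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The unit sphere of $F_{pd}$ is compact, so for each $j\in\N$ there is a finite $(1+\frac1j)$-norming set $X\subset K$ for $F_{pd}$. Apply Lemma~\ref{key} with $U=F_m|_X$ and $W=F_D|_X$. It shows that the set of tuples in $K^{n_D}$ whose entries form a $(1+\frac1j)\rho$-norming set for $F_{pd}$ is nonempty. These sets of tuples are closed and decrease with $j$, so they have a common point. We obtain a $\rho$-norming set $A$ for $F_{pd}$ with $\card A\le n_D$.

Let $f\in F_d$ and $\|f\|_A\le1$. As in \cite{BBCL,Br}, $f^p\in F_{pd}$ gives $\|f\|_K^p\le\rho$. In the real case we follow Barvinok \cite{Bv} and use the Chebyshev polynomial $\mathsf T_p$ instead of the power. Since $\|\mathsf T_p(f)\|_A\le1$, we have $\|\mathsf T_p(f)\|_K\le\rho$. So if $\|f\|_K=\cosh s>1$, then $\cosh ps\le\rho$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
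Iterating \eqref{doub} we get
\begin{equation}\label{iter}
\rho(qd,d)\le L^{\lceil\log_2q\rceil}\le Lq^{\log_2L},\qquad q,d\in\N.
\end{equation}
Apply Theorem~\ref{main} with $m=pd$, so that $D=3pd$ and $\rho\le L^2$. If $\KK=\CC$, then $\rho^{1/p}\le2^\varepsilon\le1+\varepsilon$. If $\KK=\RR$, then $\arccosh\rho\le\ln(2L^2)\le p\sqrt\varepsilon$, and $\cosh\sqrt\varepsilon\le1+\varepsilon$. The bound for $n_{3pd}/n_d$ follows from \eqref{iter}.
\end{proof}

Below we use the normalized Fej\'er kernel
\[
\psi_j(\phi):=\Bigl(\frac{\sin(j\phi/2)}{j\sin(\phi/2)}\Bigr)^2=1-\frac2{j^2}\sum_{k,l=1}^{j}\sin^2\frac{(k-l)\phi}2,\qquad j\ge2.
\]
It is an even trigonometric polynomial of degree $j-1$ with $0\le\psi_j\le1=\psi_j(0)$. If $|\phi|_*$ denotes the distance from $\phi$ to $2\pi\Z$, then
\begin{equation}\label{fejer}
\psi_j(\phi)\le\tfrac14\ \text{ if }\ |\phi|_*\ge\tfrac{2\pi}j,\qquad 1-\psi_j(\phi)\ge c\min\{1,j|\phi|_*\}^2.
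\end{equation}
Both follow from $\sin s\ge2s/\pi$ on $[0,\frac\pi2]$; for the second, when $|\phi|_*<2\pi/j$, keep only the terms with $|k-l|\le j/2$. For $\alpha,\beta\in[0,\pi]$ we also have
\begin{equation}\label{angles}
|\alpha+\beta|_*\ge|\alpha-\beta|,\qquad|\alpha+\beta|_*\ge\min\{\alpha,\pi-\alpha\}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{dub}]
Let $X\subset K$ be a finite set with pairwise distances greater than $\delta$, and put $d:=7\lceil1/\delta\rceil$. We claim that for distinct $x,y\in X$ there is
\begin{equation}\label{sep}
f\in F_d\quad\text{with}\quad\|f\|_K\le1,\quad|f(x)-f(y)|\ge\tfrac14.
\end{equation}
(A similar amplification appears in \cite{PV}.) Choose $l\in\N$ and $f_0\in F_l$, $\|f_0\|_K\le1$, so that $\alpha:=\arccos f_0(x)$ and $\beta:=\arccos f_0(y)$ satisfy $|\alpha-\beta|>l\delta$. Let $j:=\lceil2\pi/|\alpha-\beta|\rceil$, and define a polynomial $P$ of degree less than $j$ by
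\[
P(\cos\phi):=\tfrac12\bigl(\psi_j(\phi-\alpha)+\psi_j(\phi+\alpha)\bigr).
\]
Then $P(\cos\alpha)\ge\frac12$, and $P(\cos\beta)\le\frac14$ by \eqref{fejer} and \eqref{angles}. Since $(j-1)l<2\pi/\delta\le d$, the function $f=P(f_0)$ satisfies \eqref{sep}.

We now turn this pairwise separation into peak functions. The first step is a discrete analogue of the classical comparison of the Carath\'eodory and Bergman metrics. Apply Lemma~\ref{ratio} with $U=F_d|_X$, $W=F_{2d}|_X$ and $\rho'=2L$. Let $k_x\in W$ be the unit vector of $L^2(\mu)$ such that $\langle g,k_x\rangle=g(x)\kappa_W(x)^{-1/2}$ for all $g\in W$. For $x\ne y$ take $f$ from \eqref{sep} and a unit vector $h\in U$ with $h(x)^2=\kappa_U(x)$. The function $g:=(f-f(y))h\in W$ has norm at most $2$ and is orthogonal to $k_y$. Hence
\[
\frac1{32L}\le\langle g,k_x\rangle^2=\bigl\langle g,\,k_x-\langle k_x,k_y\rangle k_y\bigr\rangle^2\le4\bigl(1-\langle k_x,k_y\rangle^2\bigr).
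\]
Choose $p=p(L)\in\N$ with $(1-\frac1{128L})^{p/2}<L^{-2}$ and put $\omega:=\kappa_W^{-p/2}$. The function
\[
g_x(y):=\langle k_x,k_y\rangle^p=\omega(y)k_x(y)^p
\]
belongs to $\omega\cdot F_{2pd}|_X$, equals $1$ at $x$, and has modulus less than $L^{-2}$ on $X\setminus\{x\}$.

The spaces $F_{2pd}|_X$ and $\omega\cdot F_{6pd}|_X$ satisfy \eqref{hyp} with $\rho=L^2$, since multiplication by $\omega$ does not change dimensions. Lemma~\ref{key} gives $A\subset X$ with $\card A\le n_{6pd}$ and $1\le L^2\|g_x\|_A$ for every $x\in X$. This forces $A=X$. By \eqref{iter}, $\card X\le n_{6pd}\le C(L)\,n_{\lceil1/\delta\rceil}$. Taking $X$ maximal gives the covering statement.
\end{proof}

The lower bounds for embeddings rest on a simple observation.

\begin{Lm}\label{peak}
Let a real space $E\subset C(K)$ contain functions $f_1,\dots,f_M$ of norm one such that $|f_j|\le\eta<1$ outside $O_j$, where the Borel sets $O_j$ are pairwise disjoint. If $E$ $\lambda$-embeds into $\ell_N^\infty$, then $N\ge M(\lambda^{-1}-\eta)/(1-\eta)$.
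\end{Lm}

\begin{proof}
By the Hahn--Banach theorem there are signed measures $\nu_1,\dots,\nu_N$ on $K$ of total variation at most $1$ with $\max_i|\int f\,d\nu_i|\ge\lambda^{-1}\|f\|_K$ for $f\in E$. So for each $j$ some $i$ satisfies $\lambda^{-1}\le\eta+(1-\eta)|\nu_i|(O_j)$. It remains to note that $\sum_{i,j}|\nu_i|(O_j)\le N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{counter}]
Constants in this proof depend on $k$ and $\lambda$. Let $\eta:=1/(2\lambda)$ and $a:=\lceil3/\eta^2\rceil$. For each $r\in\N$ there is a set $X_r$ of $2^r$ unit vectors in $\RR^{ar}$ with $|\langle x,y\rangle|\le\eta$ for $x\ne y$. Indeed, by Hoeffding's inequality, independent normalized sign vectors fail to have this property with probability at most $4^re^{-\eta^2ar/2}<1$.

Let $K$ be the one-point compactification of the disjoint union of the $X_r$, and put $w_r:=\lceil2^{r/k}/r\rceil$. Let $F_d$ be spanned by the constants and, for all $r$, by the polynomials on $X_r$ of degree at most $d/w_r$ without constant term, extended by zero to $K$. This defines a filtered algebra. We have $2^{r/k}\le rw_r\le C2^{r/k}$. For $d\ge2$, the largest index $r(d)$ with $w_{r(d)}\le d$ satisfies
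\[
c(d\ln d)^k\le2^{r(d)}\le C(d\ln d)^k.
\]

The set $X_r$ contributes nothing to $n_d$ if $r>r(d)$. Otherwise it contributes at most $\min\{2^r,\binom{ar+q}{q}\}$, where $q:=\lfloor d/w_r\rfloor$. Fix $\gamma>0$ such that $\binom{ar+q}q\le2^{r/2}$ whenever $q\le\gamma r$. The indices $r$ with $q\le\gamma r$ contribute at most $C2^{r(d)/2}\le Cd^k$ in total. The remaining ones satisfy $2^{r/k}\le d/\gamma$, so they contribute at most $2(d/\gamma)^k$. Thus $n_d\le Cd^k$.

The matrix $(\langle x,y\rangle^r)_{x,y\in X_r}$ is strictly diagonally dominant, as $\eta\le\frac12$. So $n_d\ge2^r$ whenever $rw_r\le d$, and therefore $n_d\ge cd^k$. Finally, apply Lemma~\ref{peak} to the functions $\langle x,\cdot\rangle\in F_d$ and the sets $\{x\}$, $x\in X_{r(d)}$. It gives $N\ge2^{r(d)}/(2\lambda)$.
\end{proof}

We pass to polynomials. The next lemma is classical in substance and goes back to Macaulay \cite{Ma}; we include a proof.

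\begin{Lm}\label{hilb}
If the filtration has $n$ generators, then $\rho(2d,d)\le2^n$. If all weights $w_i$ equal $1$, in particular for $F_d=\PP_d^n|_K$, then
\[
\rho(D,m)\le\binom{n+D}n\Big/\binom{n+m}n\le\Bigl(\frac{D+1}{m+1}\Bigr)^n.
\]
\end{Lm}

\begin{proof}
Fix $S\subset K$. Order $\Z_+^n$ by the weighted degree $\sum w_i\alpha_i$, breaking ties lexicographically. Let $\Lambda$ be the set of $\alpha$ for which $g^\alpha|_S$ is not a linear combination of earlier monomials, and let $\Lambda_j$ be its part of weighted degree at most $j$. Then $\dim F_j|_S=\card\Lambda_j$. Multiplying a relation by $g^\beta$ shows that $\alpha\notin\Lambda$ implies $\alpha+\beta\notin\Lambda$. Hence $\alpha\mapsto(\lfloor\alpha_i/2\rfloor)_i$ maps $\Lambda_{2d}$ into $\Lambda_d$. This map is at most $2^n$-to-one, which proves the first claim.

If all $w_i=1$, let $\Lambda_j':=\{(j-|\alpha|,\alpha):\alpha\in\Lambda_j\}\subset\Z_+^{n+1}$. Decreasing a positive coordinate of an element of $\Lambda'_{j+1}$ by one gives an element of $\Lambda_j'$. Therefore
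\[
(j+1)\card\Lambda_{j+1}=\sum_{i=0}^n\sum_{\beta\in\Lambda'_{j+1}}\beta_i\le\sum_{i=0}^n\sum_{\gamma\in\Lambda'_j}(\gamma_i+1)=(j+n+1)\card\Lambda_j.
\]
So $\card\Lambda_j/\binom{n+j}n$ is nonincreasing in $j$.
\end{proof}

Property (C) now follows from Theorem~\ref{dub} with $L=2^n$.

\begin{proof}[Proof of \textup{(A)}]
Apply Theorem~\ref{main} with $p=1$ and $m=\lfloor\delta d/2\rfloor$. Then $\frac{D+1}{d+1}\le1+\delta$ and $\frac{D+1}{m+1}\le2+\frac2\delta$. Lemma~\ref{hilb} gives the required bounds for $n_D/n_d$ and $\rho(D,m)$.
\end{proof}

\begin{proof}[Proof of \textup{(B)}]
For the upper bound apply Theorem~\ref{main} with $p=\lceil3n/t\rceil$ and $m=\lfloor pd/2\rfloor$. Then $D\le2pd$, and $\rho\le4^n$ by Lemma~\ref{hilb}. Hence $\arccosh\rho\le3n\le pt$, so the set $A$ is $\lambda$-norming. Moreover,
\[
(\card A)^{1/n}\le\binom{n+2pd}n^{1/n}\le e\Bigl(1+\frac{2pd}n\Bigr)\le e\Bigl(1+\frac{2d}n+\frac{6d}t\Bigr).
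\]

For the lower bound let $K$ be the Euclidean unit ball, and suppose that $\PP_d^n|_K$ $\lambda$-embeds into $\ell_N^\infty$. Then $N\ge\binom{n+d}n\ge(1+\frac dn)^n$. This suffices if $t>\min\{n,\frac d6\}$, since then $\frac dt\le6(1+\frac dn)$.

Let $t\le\min\{n,\frac d6\}$. Put $j:=\lfloor d/2\rfloor\ge d/3$ and $r:=2\sinh(t/j)\le7t/d$, so that $1+r^2/2=\cosh(2t/j)$. For $x\in K$ the polynomial
\[
f_x(y):=\frac1{\cosh2t}\,\mathsf T_j\Bigl(1+\frac{r^2-|y-x|^2}2\Bigr)\in\PP_d^n
\]
has norm one on $K$. It is bounded in modulus by $\eta:=1/\cosh2t=1/(2\lambda^2-1)$ at the points $y\in K$ with $|y-x|\ge r$. By comparison of volumes, a maximal $2r$-separated subset of $K$ has at least $(2r)^{-n}$ points. Lemma~\ref{peak} and $2\lambda\le2e^n\le6^n$ give
\[
N\ge\frac{2\lambda+1}{2\lambda(\lambda+1)}\,(2r)^{-n}\ge\frac1{2\lambda}\Bigl(\frac d{14t}\Bigr)^n\ge\Bigl(\frac d{84t}\Bigr)^n.
\]
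Together with $N^{1/n}\ge1+\frac dn$ this proves the claim.
\end{proof}

In the rest of the paper $c$ and $C$ denote positive constants depending only on $n$. We need one fact from real algebraic geometry. Let $P_1,\dots,P_s$ be polynomials in $(z,x)\in\RR^l\times\RR^n$ of degree at most $\Delta$, where $s,\Delta\ge2$, and let
\[
\Sigma(z):=\bigl\{(\operatorname{sign}P_i(z,x))_{i=1}^s:\ x\in\RR^n\bigr\}.
\]
Then
\begin{equation}\label{cad}
\card\{\Sigma(z):z\in\RR^l\}\le(s\Delta)^{Cl}.
\end{equation}
Indeed, $n$ projection steps of the cylindrical algebraic decomposition \cite[\S\S5.1, 11.1]{BPR} produce at most $(s\Delta)^C$ polynomials in $z$ of degree at most $\Delta^C$, such that $\Sigma$ is constant on each connected component of each of their sign conditions. The sign conditions of $s'$ polynomials of degree at most $\Delta'$ on $\RR^l$ have at most $(Cs'\Delta')^l$ connected components in total \cite[Ch.~7]{BPR}.

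\begin{proof}[Proof of the upper bound in \textup{(D)}]
Let $\varepsilon\le\frac12$ and $\nu:=\binom{n+d}n$. For compact sets $K,K'\subset\RR^n$ on which $\PP_d^n$ has dimension $\nu$, put
\[
\operatorname{dist}(K,K'):=\sup_{0\ne f\in\PP_d^n}\bigl|\ln\|f\|_K-\ln\|f\|_{K'}\bigr|.
\]

\emph{Step 1. A family $\mathcal K$ of such sets of diameter at most $\ln3$ splits into at most $\exp(Cd^n\varepsilon^{-n/2})$ subfamilies of diameter at most $\varepsilon/10$.}

Suppose that the diameter of $\mathcal K$ is at most $\sigma\le\ln3$. Let $K^*$ be the closure of the union of its members. Then $\|f\|_{K^*}\le e^\sigma\|f\|_K$ for $K\in\mathcal K$ and $f\in\PP_d^n$; in particular $K^*$ is compact. By (C) we can partition $K^*$ into at most $Cd^n\sigma^{-n/2}$ pieces of diameter at most $\sqrt\sigma/(6d)$ in the Dubiner metric of $K^*$. Group the members of $\mathcal K$ according to the pieces they meet.

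Let $K,K'$ be in the same group and let $\|f\|_{K^*}=1$. Take a point of one of these sets where $|f|$ is maximal, and a point of the other set in the same piece. Comparing the values of $f$ shows that $\arccos\|f\|_K$ and $\arccos\|f\|_{K'}$ differ by at most $\sqrt\sigma/6$. Both angles lie in $[0,\arccos e^{-\sigma}]$, where $|(\ln\cos)'|\le\sqrt{e^{2\sigma}-1}\le3\sqrt\sigma$. Hence $\operatorname{dist}(K,K')\le\sigma/2$.

Thus $\mathcal K$ splits into at most $\exp(Cd^n\sigma^{-n/2})$ groups of diameter at most $\sigma/2$. We iterate with $\sigma=2^{-j}\ln3$, $j=0,1,\dots$, and sum the geometric series in the exponent.
\smallskip

\emph{Step 2. Reduction to families of bounded diameter.}

To each $K$ attach a tuple $z=(z_1,\dots,z_M)\in K^M$, where $M\le Cd^n$ is independent of $K$, as follows. The first $\nu$ entries maximize the modulus of the Vandermonde determinant $V$ of $\PP_d^n$ on $K^\nu$. The other entries form a $2$-norming set, which exists by (B). The Lagrange polynomials for $z_1,\dots,z_\nu$ have the form $\ell_i^z(x)=V_i(z,x)/V(z)$ with polynomials $V_i$, and $|\ell_i^z|\le1$ on $K$. Put $h:=1/\lceil10\nu/\varepsilon\rceil$ and apply \eqref{cad}, with $l=nM$, to the polynomials
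\[
V(z),\qquad V_i(z,x)-jhV(z),\qquad V_i(z,z_k)-jhV(z),
\]
where $i\le\nu$, $k\le M$ and $j\in\Z$, $|j|\le1/h$. The attached tuples fall into at most $\exp(Cd^n\ln(d/\varepsilon))$ classes with the same $\Sigma(z)$. Fix a representative of each class.

Let $z$ be attached to $K$, and let $z'$ represent its class. For each $x\in K$ there is $x'\in\RR^n$ such that $(z,x)$ and $(z',x')$ have the same sign vector. Then $|\ell_i^z(x)-\ell_i^{z'}(x')|\le h$ for all $i$. The same inequality holds for $x=z_k$, $x'=z'_k$. Let $K'$ be the finite set consisting of the points $z'_k$ and of one $x'$ for each sign vector that occurs on $K$. Define an operator $T$ on $\PP_d^n$ by $T\ell_i^z:=\ell_i^{z'}$.

For $f=\sum b_i\ell_i^z$ we have $\max|b_i|\le\min\{\|f\|_z,\|Tf\|_{z'}\}$, while $|f(x)-Tf(x')|\le\frac\varepsilon{10}\max|b_i|$ for the pairs $x,x'$ above. So for $f\neq0$ both ratios $\|Tf\|_{K'}/\|f\|_K$ and $\|Tf\|_{z'}/\|f\|_z$ lie in $[e^{-\varepsilon/10},e^{\varepsilon/10}]$. Consequently
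\[
d_{BM}\bigl(\PP_d^n|_K,\PP_d^n|_{K'}\bigr)\le e^{\varepsilon/5},
\]
and $K'$ contains $z'$ as a $3$-norming subset. For fixed $z'$, the sets with the latter property form a family of diameter at most $\ln3$.

Apply Step 1 to each of these families and choose one set from each subfamily. Every space in the closure of $\widetilde\PP_{d,n}$ is then within distance $e^{2\varepsilon/5}<1+\varepsilon$ of one of the chosen spaces. Therefore $H_{d,n}(\varepsilon)\le Cd^n(\ln(d/\varepsilon)+\varepsilon^{-n/2})$, which gives the claim.
\end{proof}

\begin{proof}[Proof of the lower bound in \textup{(D)}]
Let $Q:=[-1,1]^n$. We call the numbers $\arccos x_i$ the \emph{angles} of $x\in Q$, and put $\sigma(x,y):=\max_i|\arccos x_i-\arccos y_i|$. Let $J:=50nd$ and $R:=\lfloor c_0/\sqrt\varepsilon\rfloor$, where $c_0=c_0(n)$ is chosen below. The constants $c,C$ that precede this choice do not depend on $c_0$. We take $\varepsilon_0\le\frac14$ so small that $R\ge2$. Let $Z$ and $Y$ be the sets of points all of whose angles belong, respectively, to
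\[
\Bigl\{\frac\pi J\Bigl(k-\frac12\Bigr):1\le k\le J\Bigr\}\quad\text{and}\quad\Bigl\{\frac\pi J\Bigl(k+\frac l{4R}\Bigr):1\le k<J,\ 0\le l<R\Bigr\}.
\]
Put $X:=Z\cup Y$. Distinct points of $X$ satisfy $\sigma\ge\pi/(4RJ)$, and $\sigma\ge\pi/(4J)$ if one of them is in $Z$. Bernstein's inequality gives
\begin{equation}\label{bern}
|f(x)-f(y)|\le d\,\|f\|_Q\sum_{i=1}^n|\arccos x_i-\arccos y_i|,\qquad f\in\PP_d^n,
\end{equation}
so $Z$ is $2$-norming for $\PP_d^n|_Q$. We consider the spaces $E_S:=\PP_d^n|_S$ with $Z\subset S\subset X$. They lie in the closure of $\widetilde\PP_{d,n}$, and there are $2^{((J-1)R)^n}$ sets $S$.

Let $j:=\lfloor d/2\rfloor+1$. For $x\in X$ and $y\in Q$ with angles $\alpha_i$ and $\beta_i$ put
\[
f_x(y):=1-\frac1n\sum_{i=1}^n\bigl(1-\psi_j(\beta_i-\alpha_i)\bigr)\bigl(1-\psi_j(\beta_i+\alpha_i)\bigr).
\]
Each summand is an even trigonometric polynomial in $\beta_i$ of degree at most $d$. So $f_x\in\PP_d^n$, and $0\le f_x\le1=f_x(x)$ on $Q$. By \eqref{fejer} and \eqref{angles},
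\begin{gather}
f_x(y)\le1-c\min\{1,d\sigma(x,y)\}^2,\label{near}\\
f_x(y)\le1-\tfrac1{2n}\quad\text{if}\quad\sigma(x,y)\ge4\pi/d.\label{far}
\end{gather}

Fix $S_0$. We count the sets $S$ with $d_{BM}(E_S,E_{S_0})<(1+\varepsilon)^2$. For each of them choose an invertible operator $T$ on $\PP_d^n$ with
\[
(1-2\varepsilon)\|Tg\|_S\le\|g\|_{S_0}\le\|Tg\|_S.
\]
For each $z\in Z$ there are a point $\tau(z)\in S_0$ and a sign $s(z)$ such that the functional $f\mapsto s(z)(T^{-1}f)(\tau(z))$ is at least $1-2\varepsilon$ at $f_z$. This functional has norm at most one on $E_S$, so it has the form $\sum_{x\in S}a_xf(x)$ with $\sum|a_x|\le1$. Put $b:=\sum_{x\ne z}|a_x|$. By \eqref{near}, $f_z\le1-c$ on $X\setminus\{z\}$, whence
\[
1-2\varepsilon\le a_z+(1-c)b\le1-cb.
\]
Thus $b\le C\varepsilon$ and $|1-a_z|\le C\varepsilon$. It follows that
\begin{equation}\label{code}
|Tg(z)-s(z)g(\tau(z))|\le C\varepsilon\|g\|_{S_0},\qquad z\in Z,\ g\in\PP_d^n.
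\end{equation}

\emph{The pair $(\tau,s)$ determines $S$.} Suppose that $S'$, with operator $T'$, gives the same pair. Since $Z$ is $2$-norming, \eqref{code} yields $\|Tg-T'g\|_Q\le C\varepsilon\|g\|_{S_0}$. If $x\in S\setminus S'$, then $g:=T^{-1}f_x$ has $\|g\|_{S_0}\le1$, and by \eqref{near}
\[
1-2\varepsilon\le\|g\|_{S_0}\le\|T'g\|_{S'}\le\|f_x\|_{S'}+C\varepsilon\le1-cR^{-2}+C\varepsilon.
\]
We choose $c_0$ so small that this is impossible. Then $S\subset S'$, and $S=S'$ by symmetry.

\emph{There are few pairs $(\tau,s)$.} Let $z,z'\in Z$ be neighbours, that is, their angles differ in just one coordinate and by $\pi/J$. For $g:=f_{\tau(z)}$ we have $\|g\|_{S_0}=1$ and $\|Tg\|_Q\le4$. By \eqref{bern} and \eqref{code},
\[
1-g(\tau(z'))\le\frac{4\pi d}J+C\varepsilon<\frac1{2n}
\]
if $\varepsilon_0$ is small. Now \eqref{far} gives $\sigma(\tau(z),\tau(z'))<4\pi/d$. So once $\tau(z)$ is known, there are at most $(CR)^n$ choices for $\tau(z')$. Following a spanning tree of the grid $Z$, we see that the number of pairs is at most
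\[
2^{J^n}\cdot\card X\cdot(CR)^{nJ^n}\le\exp(Cd^n\ln R).
\]

Hence an open ball of radius $1+\varepsilon$ contains $E_S$ for at most $\exp(Cd^n\ln R)$ sets $S$. Decreasing $\varepsilon_0$ once more, we obtain
\[
H_{d,n}(\varepsilon)\ge((J-1)R)^n\ln2-Cd^n\ln R\ge c\,d^n\varepsilon^{-n/2}.\qedhere
\]
\end{proof}

\end{document}
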